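\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Flattening of corners and blow-up for vortex patches]{On the flattening of corners and blow-up for Euler vortex patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vortex patches of the two dimensional Euler equation in the whole plane, with boundary regularity between $C^1$ and $C^{1,\gamma}$. First, we prove that an obtuse corner disappears instantly: for small positive times the tangent to the boundary is Dini continuous and the velocity is Lipschitz. Second, for every $\mu>1$ we construct a single patch whose tangent has modulus of continuity $|\log r|^{-\mu}$, which keeps this regularity up to a finite time $t_*$ and then forms a corner. The velocity gradient blows up at the rate $(t_*-t)^{-1}$. Hence the global regularity theorem of Chemin and of Bertozzi and Constantin fails in $C^1$, in the Dini class, in $H^{3/2}$, and for every logarithmic modulus.
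\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

We consider the incompressible Euler equation in $\R^2=\C$, written for the vorticity:
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad
u(z,t)=\frac{i}{2\pi}\int_{\C}\frac{\omega(w,t)}{\bar z-\bar w}\,dA(w).
\end{equation}
This is the case $\alpha=0$ of the generalized SQG family $u=\nabla^\perp(-\Delta)^{-1+\alpha/2}\omega$. Bounded and compactly supported data give a unique global weak solution, transported by a flow of homeomorphisms \cite{Y}. In particular, the characteristic function of a bounded domain evolves as a vortex patch,
\begin{equation}\label{patch}
\omega(\cdot,t)=\chi_{D(t)}.
\end{equation}

Majda \cite{M} suggested that a regular patch boundary could become singular in finite time. Computations in \cite{Bu} pointed to the formation of a corner, and were disputed in \cite{DM}. Chemin \cite{Ch} and Bertozzi and Constantin \cite{BC} then proved that $C^{1,\gamma}$ boundaries, $0<\gamma<1$, stay $C^{1,\gamma}$ for all time. See also \cite{Se}, and \cite{Mag} for recent work on this persistence. Kiselev and Luo \cite{KL} showed that $W^{2,p}$ regularity, $1<p<\infty$, persists as well, while $C^2$ regularity does not.

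The H\"older condition is more than is needed for a Lipschitz velocity, since Dini continuity of the tangent suffices. Lee \cite{L} proved local well-posedness for a class of moduli which includes $|\log r|^{-\mu}$ with $\mu>3$. To our knowledge, it has remained open whether such patches stay regular for all time.

Patches with singular boundary have also been studied. Danchin \cite{D1,D2} proved that regularity persists away from the singular set and that cusps propagate. Elgindi and Jeong \cite{EJ} developed a well-posedness theory for corners under rotational symmetry, and showed that corners are ill-posed without it. The numerical studies \cite{CS,CD} predict that an acute corner turns at once into a cusp and that an obtuse corner becomes flat. Elgindi and Jo \cite{EJo} proved the cusp formation by reducing the dynamics near the corner to an ordinary differential system in the variable $t|\log r|$. That work is the closest to ours. As far as we know, it describes the patch near the corner in terms of area, and gives neither regularity of the boundary nor a Lipschitz bound for the velocity there.

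For $\alpha>0$, singularities were found on the half-plane by Kiselev, Ryzhik, Yao and Zlato\v{s} \cite{KRYZ}, and for touching patches in the plane by Jeon and Zlato\v{s} \cite{JZ}. Gancedo and Patel \cite{GP} enlarged the range of $\alpha$ in \cite{KRYZ} by passing to rougher boundaries, which they control through a cancellation in the constant speed parametrization. Here we study rough boundaries for $\alpha=0$, with no fixed boundary, no symmetry and no contact between patches.

On a rectifiable Jordan curve $\Gamma$, let $T_p$ be the unit tangent at $p$ and let $d(p,q)$ be the length of the shorter arc between $p$ and $q$. We write
$$
F(p,q)=\frac{d(p,q)}{|p-q|},\qquad \varphi_\mu(\ell)=\big(\log(2+1/\ell)\big)^{-\mu}.
$$
The arc-chord condition is $F\in L^\infty$. A $C^1$ Jordan curve is of class $C^{1,\varphi_\mu}$ if $|T_p-T_q|\le C\varphi_\mu(d(p,q))$. The modulus $\varphi_\mu$ is Dini exactly when $\mu>1$. We say that a domain has \emph{one corner of angle $\Theta$} if it is bounded by a Jordan curve with arc-length parametrization $z_0\in C^{1,\gamma}([0,L])$, for some $0<\gamma<1$, and its interior angle at $z_0(0)=z_0(L)$ is $\Theta$. The norm $\|\nabla u\|_{L^\infty}$ is the Lipschitz constant of $u$.

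\begin{thm}[\bfseries Flattening of corners]\label{flat}
Suppose $0<|\Theta-\pi|<\pi/2$. There is a number $a_\infty=a_\infty(\Theta)>1$, which tends to infinity as $|\Theta-\pi|\to\pi/2$, with the following property. Let $D(0)$ have one corner of angle $\Theta$ and let $1<\mu<2a_\infty-1$. Then there are $t_0,C>0$ such that, for $0<t\le t_0$, the boundary $\partial D(t)$ is a $C^1$ Jordan curve and
\begin{equation}\label{main1}
\|F\|_{L^\infty}\le C,\qquad |T_p-T_q|\le Ct^{-\mu-1}\varphi_\mu(d(p,q)),
\end{equation}
\begin{equation}\label{main2}
\frac1{2t}\le\|\nabla u(t)\|_{L^\infty}\le\frac Ct .
\end{equation}
If $\gamma>1/2$, the boundary is also of class $H^{3/2}$, with
\begin{equation}\label{main3}
\iint\frac{|T_p-T_q|^2}{d(p,q)^2}\,ds(p)\,ds(q)\le\frac Ct .
\end{equation}
\end{thm}

This confirms the numerical prediction for obtuse corners. It also places $D(t)$ in a regular class for $t>0$, so that we can reverse time, as was done for the splash singularity of water waves in \cite{CCFGG}. We obtain the following.

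\begin{thm}[\bfseries Finite time singularity]\label{blow}
For every $\mu>1$ there are a time $t_*>0$ and a bounded simply connected domain $D(0)$ such that the solution of \eqref{euler}--\eqref{patch} satisfies:
\begin{enumerate}
\item $\partial D(t)$ is of class $C^{1,\varphi_\mu}\cap H^{3/2}$ for $0\le t<t_*$, and $\|F\|_{L^\infty}$ is bounded on $[0,t_*]$;
\item $\frac12(t_*-t)^{-1}\le\|\nabla u(t)\|_{L^\infty}\le C(t_*-t)^{-1}$ for $0\le t<t_*$;
\item $\partial D(t_*)$ is smooth except at one point, where it has an obtuse corner.
\end{enumerate}
\end{thm}

Thus the hypothesis of \cite{Ch,BC} cannot be weakened to any power of the logarithm. We do not decide the case of intermediate moduli such as $\exp(-|\log r|^{1/2})$. Nor do we treat the right angle, or the instantaneous loss of $C^1$ regularity.

Let us describe the main difficulty. The tangent is driven by a complex strain $S$, and the boundary is stretched at a rate $\lambda$. At distance $r$ from the corner, $S$ is close to $t^{-1}\sigma(t\log(1/r))$, where $\sigma$ solves an ordinary differential system. This variable and this type of reduction are taken from \cite{EJo}, and the idea of isolating the strain of the larger scales goes back to \cite{KS}. A Gronwall argument justifies the reduction only while $t\log(1/r)$ is bounded. At smaller scales the strain has size $1/t$, so its sign must be used. Here we use an elementary identity, as in \cite{GP},
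\begin{equation}\label{GPid}
T_p\cdot(T_p-T_q)=\tfrac12|T_p-T_q|^2 .
\end{equation}
It turns the tangential terms in the equation for $|T_p-T_q|$ into a pure damping, with no error involving $\lambda_p-\lambda_q$. The total damping rate is close to $2a_\infty/t$. We show that $a_\infty>1$, and propagate a modulus of continuity, in the spirit of \cite{KNV}, which decays almost like $(t\log(1/r))^{-2a_\infty}$. This decay makes the contributions of the small scales to the strain summable, and the argument closes.

The paper is organized as follows. In Section \ref{contour} we derive the equation for the tangent. In Section \ref{ode} we study the ordinary differential system. Section \ref{proof1} contains the a priori estimates and the proof of Theorem \ref{flat}. Theorem \ref{blow} is deduced in Section \ref{proof2}.

\section{Contour Equation for the Unit Tangent}\label{contour}

We use two known results. First, a patch bounded by a $C^\infty$ Jordan curve keeps this property for all time, and the Lagrangian parametrization $z(\zeta,t)$ of its boundary is smooth \cite{Ch,BC}. Second, if initial vorticities are uniformly bounded, have a common compact support and converge in $L^1$, then the velocities and the flows converge locally uniformly in space and time \cite{Y}, \cite[Chapter 8]{MB}.

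Let $\Gamma=\partial D(t)$ be smooth and positively oriented, and let
$\mathcal Cf(z)=\frac1{2\pi i}\oint_\Gamma\frac{f(w)}{w-z}\,dw$. The Cauchy--Pompeiu formula and an integration by parts give, off $\Gamma$,
$$
\bar u=-\tfrac i2\,\bar z\,\chi_D+\tfrac i2\,\mathcal C[\bar w],\qquad
\partial_z\bar u=\tfrac i2\,\mathcal C[\bar T^2].
$$
Define the strain $S_p$, for $p\in\Gamma$, by
\begin{equation}\label{S}
\bar S_p=\frac1{4\pi}\oint_\Gamma\frac{\bar T_w^2-\bar T_p^2}{w-p}\,dw .
\end{equation}
The function $\partial_z\bar u$ is holomorphic off $\Gamma$ and vanishes at infinity. Its boundary values are $\bar S$ from outside and $\bar S+\frac i2\bar T^2$ from inside. Therefore, with $s$ the arc length,
\begin{equation}\label{us}
\partial_su=S\bar T\ \text{ on }\Gamma,\qquad \|\nabla u\|_{L^\infty}\le\|S\|_{L^\infty}+1 .
\end{equation}

From now on, points of $\Gamma$ are particles moving with the flow, and a dot is the time derivative along them. Writing $T=e^{i\theta}$, we get from \eqref{us}
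\begin{equation}\label{Teq}
\dot T=S\bar T-\lambda T,\qquad \dot\theta=\im(Se^{-2i\theta}),\qquad \lambda=\re(S\bar T^2).
\end{equation}
The length of a material arc has derivative $\int\lambda\,ds$ over that arc.

\begin{lemma}\label{pair}
Whenever $T_p\ne T_q$,
$$
\frac d{dt}|T_p-T_q|\le-\Big(\re(S_p\bar T_p\bar T_q)+\frac{\lambda_p+\lambda_q}2\Big)|T_p-T_q|+|S_p-S_q| .
$$
\end{lemma}

\begin{proof}
Let $V=T_p-T_q$. Then
$\dot V=S_p\bar V+(S_p-S_q)\bar T_q-(\lambda_pT_p-\lambda_qT_q)$.
By \eqref{GPid}, $\re(\bar VT_p)=-\re(\bar VT_q)=\frac12|V|^2$. Also $\bar V^2=-|V|^2\bar T_p\bar T_q$. Multiplying $\dot V$ by $\bar V$ and taking real parts gives the claim.
\end{proof}

We will use the following form of the maximum principle twice.

\begin{lemma}\label{mp}
Let $X$ be compact, let $G\ge0$ be continuous on $X\times[0,t']$, and let $M(t)=\max_XG(\cdot,t)$. Suppose that, on the set where $G>M/2$, the function $G$ is locally Lipschitz in time and $\partial_tG\le C$ for almost every time. Then $M(t)\le M(0)+Ct$.
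\end{lemma}

\begin{proof}
Let $\kappa>0$, and suppose that $M(t)=M(0)+\kappa+(C+\kappa)t$ for a first time $t_1>0$. At a point of maximum, $G>M/2$ for $t$ near $t_1$. So $G(t)\ge M(t_1)-C(t_1-t)$ for $t$ slightly less than $t_1$, which contradicts the choice of $t_1$.
\end{proof}

\section{The Self-Similar System}\label{ode}

Let $\beta_0=\pi-\Theta$ be the jump of the tangent angle at the corner. For $\xi\ge0$ we consider
\begin{equation}\label{sys}
\theta_\pm'=\im\Big(\frac{\sigma}{\xi}\,e^{-2i\theta_\pm}\Big),\qquad
\sigma(\xi)=\frac1{4\pi}\int_0^\xi\big(e^{2i\theta_+}-e^{2i\theta_-}\big)d\xi',
\end{equation}
with $\theta_\pm(0)=\pm\beta_0/2$. We have $|\sigma|\le\xi/2\pi$, and the right-hand side at $\xi$ is Lipschitz in $\theta_\pm$ for the supremum norm on $[0,\xi]$. By Picard iteration there is a unique global solution for each real $\beta_0$, and it depends continuously on $\beta_0$.

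\begin{lemma}\label{odelemma}
Let $0<|\beta_0|<\pi/2$. There are $\theta_\infty\in\R$ and $a_\infty>1$ such that
$$
\theta_\pm(\xi)\to\theta_\infty,\qquad \sigma(\xi)\to\sigma_\infty=a_\infty e^{2i\theta_\infty}\qquad\text{as }\xi\to\infty .
$$
Moreover, $a_\infty\to\infty$ as $|\beta_0|\to\pi/2$.
\end{lemma}

\begin{proof}
By the symmetry $(\theta_\pm,\sigma)\mapsto(-\theta_\pm,\bar\sigma)$ we may assume $\beta_0>0$. Put $\beta=\theta_+-\theta_-$, $\phi=(\theta_++\theta_-)/2$ and $a+ib=\sigma e^{-2i\phi}$. Then
\begin{align*}
\xi\beta'&=-2a\sin\beta, & \xi\phi'&=b\cos\beta,\\
\xi a'&=2b^2\cos\beta, & \xi b'&=\tfrac{\xi}{2\pi}\sin\beta-2ab\cos\beta .
\end{align*}
Since $a/\xi$ is bounded, $\beta$ stays in $(0,\pi)$. The equations give $(b/\sin\beta)'=1/2\pi$. Consequently
\begin{equation}\label{first}
b=\frac\xi{2\pi}\sin\beta,\qquad \xi(|\sigma|^2)'=2b^2 .
\end{equation}
While $\beta<\pi/2$, the function $a$ increases from $0$ and $\beta$ decreases. So this is the case for all $\xi$.

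Next, $\xi(\log\tan(\beta/2))'=-2a$. If $a$ reaches the value $1$, then $\beta\le C\xi^{-2}$ and $b\le C\xi^{-1}$ for large $\xi$, and $a'$ is integrable. Thus, in any case, $a$ has a finite limit $a_\infty>0$. As $\cos\beta\ge\cos\beta_0$, it follows that $\int_0^\infty b^2\,d\xi/\xi<\infty$. By \eqref{first}, $|\sigma|^2=a^2+b^2$ converges. Hence $b^2$ converges, and its limit must be $0$. We conclude that
$$
a_\infty^2=\int_0^\infty2b^2\,\frac{d\xi}\xi>\int_0^\infty2b^2\cos\beta\,\frac{d\xi}\xi=a_\infty ,
$$
so $a_\infty>1$. Then $\beta\to0$ and $b\le C\xi^{-1}$ for large $\xi$, so that $\phi$ converges.

For $\beta_0=\pi/2$ the solution is $\theta_\pm=\pm\pi/4$, $\sigma=i\xi/2\pi$. By \eqref{first}, $a_\infty\ge|\sigma(\xi)|$ for every $\xi$. Continuous dependence gives $\liminf_{\beta_0\to\pi/2}a_\infty\ge\xi/2\pi$, and $\xi$ is arbitrary.
\end{proof}

With this $\sigma$, let $\vartheta(\xi;\theta^0)$ solve the first equation in \eqref{sys} with $\vartheta(0;\theta^0)=\theta^0$. It is increasing in $\theta^0$, it commutes with shifts of $\theta^0$ by $2\pi$, and
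\begin{equation}\label{vartheta}
|\partial_\xi\vartheta|\le\frac1{2\pi},\qquad |\partial_{\theta^0}\vartheta|\le e^{\xi/\pi},\qquad \vartheta(\xi;\pm\beta_0/2)=\theta_\pm(\xi).
\end{equation}

\section{Proof of Theorem \ref{flat}}\label{proof1}

We round the corner at scale $\eps$, prove estimates that are uniform in $\eps$, and pass to the limit.

\subsection{Approximation and choice of the modulus}
Dilations and rotations map patch solutions to patch solutions without changing time. So we may assume that $L=1/10$ and that $z_0$ is positively oriented. Extending $z_0$ periodically, we may also assume $z_0'(0^\pm)=e^{\pm i\beta_0/2}$.

Let $z_0^\eps$ be the convolution of $z_0$ with a nonnegative mollifier supported in $[-\eps,\eps]$. Since $|\beta_0|<\pi/2$, on each short parameter interval $z_0'$ has real part at least $1/2$ after a rotation, and $\partial_\zeta z_0^\eps$ inherits this property. Also $z_0^\eps\to z_0$ uniformly. Hence, for small $\eps$, the curve $z_0^\eps$ is a smooth Jordan curve with $\frac12\le|\partial_\zeta z_0^\eps|\le1$, with length in $[3L/4,L]$, and with $\|F\|_{L^\infty}\le K_0$ for some $K_0\ge1$ independent of $\eps$.

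Let $\Gamma=\Gamma^\eps(t)$ be the boundary of the corresponding solution. We call $o$ the particle with label $\zeta=0$. The \emph{core} is the material arc $|\zeta|\le\eps$, and $r_o(t)$ is its length. Define
$$
r_p=d(p,o)+r_o,\qquad \tau_p=\log\frac1{r_p},\qquad \xi_p=t\tau_p,
$$
$$
r_{pq}=\min(r_p,r_q),\qquad x_{pq}=\frac{d(p,q)}{r_{pq}} .
$$
The function $r$ is $1$-Lipschitz with respect to $d$.

At $t=0$, $r_p$ is comparable to $|\zeta|+\eps$. The function $z_0'$ is H\"older apart from its jump, and the mollification spreads this jump over the core. If the arc from $p$ to $q$ meets the core, the jump contributes at most $C\min(1,d(p,q)/\eps)\le Cx_{pq}^\gamma$ to $|T_p-T_q|$. Therefore, with constants independent of $\eps$:
\begin{enumerate}
\item[(I1)] $|T_p-T_q|\le A_0x_{pq}^\gamma$ at $t=0$.
\item[(I2)] Modulo $2\pi$, the initial angle $\theta_p^0$ is within $Cr_p(0)^\gamma$ of $[-|\beta_0|/2,|\beta_0|/2]$. If $p$ is outside the core and $\pm\zeta>0$, it is within $Cr_p(0)^\gamma$ of $\pm\beta_0/2$.
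\end{enumerate}

We now fix the constants. Let
$$
\nu=\mu+1\in(2,2a_\infty),\qquad \delta=\tfrac14\min(1,2a_\infty-\nu),\qquad \eta=\frac{\delta}{9a_\infty}.
$$
By Lemma \ref{odelemma} there is $\xi_1\ge\nu$ such that
\begin{equation}\label{xi1}
|\theta_\pm(\xi)-\theta_\infty|\le\eta,\qquad |\sigma(\xi)-\sigma_\infty|\le\eta\qquad\text{for }\xi\ge\xi_1-1 .
\end{equation}
Set
$$
m(\xi)=\begin{cases}e^{\xi},&0\le\xi\le\xi_1,\\ e^{\xi_1}(\xi_1/\xi)^{\nu},&\xi\ge\xi_1 .\end{cases}
$$
This function is bounded and integrable, and $|m'/m|\le1$. The modulus we propagate, and the associated norm, are
$$
W_{pq}=m\Big(t\log\frac1{r_{pq}}\Big)\,x_{pq}^\gamma,\qquad N(t)=\sup_{p\ne q}\frac{|T_p-T_q|}{W_{pq}} .
$$
Since $\Gamma$ is smooth, the quotient extends continuously by zero to the diagonal, and $N$ is continuous. Finally, let $K=4K_0e^{\xi_1}$ and $A=2A_0$.

\begin{prop}\label{apriori}
There is $t_0>0$, independent of $\eps$, such that for $0\le t\le t_0$
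\begin{equation}\label{boot}
\|F\|_{L^\infty}\le K,\qquad N\le A,\qquad L/2\le|\Gamma|\le2L .
\end{equation}
\end{prop}

These inequalities are strict at $t=0$. By continuity, it is enough to assume \eqref{boot} on $[0,t']$, with $t'\le t_0$, and to show that they are then strict on $[0,t']$. We do this in Sections \ref{strain}--\ref{arcchord}.

Constants $C$ may depend on $D(0)$, $\gamma$ and $\mu$, and so on $K$, $A$ and $m$. They do not depend on $\eps$, $t'$ or $t_0$. We start with $t_0\le\min(\gamma/4,(1-\gamma)/2,1/8)$ and reduce $t_0$ finitely many times. By \eqref{boot}, $\tau_p\ge1$ for all $p$, and the point farthest from $o$ along $\Gamma$ has $r\ge1/40$.

\subsection{Controlling the strain}\label{strain}
Let $r_p\le r_q$. We join $p$ to $q$ by a chain. First we go to the point which has the same $r$ as $p$ and lies on the same side of $o$ as $q$. Then we move towards $q$, doubling $r$ at every step but the last. Consecutive points have $x\le2$. Since $|m'/m|\le1$, the sum of $W$ over the steps is at most $C_0I_{pq}$, where $C_0$ is absolute and
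$$
I_{pq}=m(\xi_p)+\int_{\tau_q}^{\tau_p}m(t\tau)\,d\tau .
$$
As $r_q\le(1+x_{pq})r_p$, we obtain
\begin{equation}\label{chain}
|T_p-T_q|\le C_0NI_{pq},\qquad I_{pq}\le m(\xi_p)(1+x_{pq})^{t}\big(1+\log(1+x_{pq})\big).
\end{equation}
Because $t\le\gamma/4$, there is $R\ge2$, depending only on $\gamma$, such that
\begin{equation}\label{far}
|T_p-T_q|\le\tfrac12NW_{pq}\qquad\text{if }x_{pq}\ge R .
\end{equation}

The next lemma is a weighted version of Privalov's estimate. We parametrize $\Gamma$ by the signed arc length $s\in[-|\Gamma|/2,|\Gamma|/2]$ from $o$, and write $\langle T\rangle_s=\frac1s\int_0^sT$. By \eqref{boot}, $|\langle T\rangle_s|\ge1/K$.

\begin{lemma}\label{privalov}
The following bounds hold:
\begin{align}
|S_p-S_q|&\le CNW_{pq}\qquad\text{if }x_{pq}\le R,\label{Sa}\\
|S_p-S_q|&\le CI_{pq}\le C(1+\tau_p-\tau_q)\qquad\text{if }r_p\le r_q,\label{Sb}\\
|S_p|&\le C\min(\tau_p,1/t),\label{Sc}\\
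\Big|S_p-\frac1{4\pi}&\int_{|s|>2r_p}\frac{T(s)}{\overline{\langle T\rangle_s}}\,\frac{ds}s\Big|\le C.\label{Sd}
\end{align}
\end{lemma}

\begin{proof}
We first show that, for $y\in\Gamma$ and $\ell>0$,
\begin{equation}\label{wind}
\Big|\int_{d(w,y)>\ell}\frac{dw}{w-y}\Big|\le C .
\end{equation}
The arc $J=\{d(w,y)\le\ell\}$ has length at most $2\ell$. If $c=c(K)$ is small, comparing areas shows that there is a point $y'$ with $|y'-y|\le\ell/2K$ and $\operatorname{dist}(y',J)\ge c\ell$. On $\Gamma\setminus J$ we have $|w-y|\ge d(w,y)/K\ge2|y-y'|$. So replacing $y$ by $y'$ in the integrand changes the integral by at most $C$. The integral of $dw/(w-y')$ over $\Gamma$ is $0$ or $2\pi i$, and over $J$ it is at most $2/c$. This proves \eqref{wind}.

Put $f=\bar T^2$. Let $\rho\le r_y\le(1+R)\rho$ and $H=Nm(t\log(1/\rho))\rho^{-\gamma}$. The definition of $N$ and the bound $|m'/m|\le1$ give
$$
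|f(w)-f(y)|\le CH\,d(w,y)^\gamma g(w),\qquad g(w)=\max(1,\rho/r_w)^{(1+\gamma)/2}.
$$
We have $\int_{d(w,y)\le\ell}g\,ds\le C\ell$ for every $\ell$. Indeed, $g\le2$ on this arc if $\ell\le\rho/2$, and $\int_\Gamma(g-1)\,ds\le C\rho$ because $r_w\ge d(w,o)$. Summing over dyadic arcs, we get
\begin{equation}\label{dyadic}
\int_{d(w,y)\le\ell}\frac{|f(w)-f(y)|}{d(w,y)}\,ds+\ell\int_{d(w,y)>\ell}\frac{|f(w)-f(y)|}{d(w,y)^2}\,ds\le CH\ell^\gamma .
\end{equation}

For \eqref{Sa}, take $\rho=r_{pq}$ and $\ell=d(p,q)$, so that $H\ell^\gamma=NW_{pq}$. The arc $d(w,p)\le2\ell$ contributes at most $CH\ell^\gamma$ to each of $S_p$ and $S_q$, by \eqref{dyadic}. On the rest of $\Gamma$ the difference of the integrands in \eqref{S} is
$$
(f(w)-f(q))\Big(\frac1{w-p}-\frac1{w-q}\Big)+\frac{f(q)-f(p)}{w-p}.
$$
The first term is controlled by \eqref{dyadic} and the second by \eqref{wind}. This proves \eqref{Sa}.

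Summing \eqref{Sa} along the chain gives \eqref{Sb}. At the point farthest from $o$, \eqref{dyadic} gives $|S|\le C$. Then \eqref{Sc} follows from \eqref{Sb}, since $m$ is bounded and integrable.

For \eqref{Sd}, the arc $|s|\le2r_p$ contributes $O(1)$ to \eqref{S}, by \eqref{dyadic} with $y=p$ and $\rho=r_p$. For $|s|>2r_p$ we replace $(w-p)^{-1}$ by $(w-o)^{-1}$. The error is $O(r_p/s^2)$, whose integral is $O(1)$. The term containing $f(p)$ is then $O(1)$ by \eqref{wind}. In the remaining term, $dw=T\,ds$ and $w-o=s\langle T\rangle_s$. Taking conjugates gives \eqref{Sd}.
\end{proof}

\subsection{Controlling the tangential motion}
For almost every $t$, $\dot r_p$ is the sum of the integrals of $\lambda$ over the core and over the shorter arc from $o$ to $p$. These arcs have total length $r_p$ and lie in $\{r_w\le2r_p\}$. Moreover,
$$
\int_\Gamma\log^+(r_p/r_w)\,ds(w)\le2r_p .
$$
By \eqref{Sb}, the mean of $|S_w-S_p|$ over these arcs is at most $C$.

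The same is true of the shorter arc from $q$ to $p$ when $r_q\le r_p$. On that arc $r_w\le3r_p$, and either $r_w\ge r_p/2$ throughout or the arc has length at least $r_p/2$. Also, by \eqref{us}, the derivative of $p-q$ is $S_p\overline{(p-q)}+O(d(p,q))$. Hence, for $r_q\le r_p$,
\begin{equation}\label{rates}
|\dot\tau_p|,\quad\Big|\frac d{dt}\log d(p,q)\Big|,\quad\Big|\frac d{dt}\log|p-q|\Big|\ \le\ |S_p|+C .
\end{equation}

In particular $|\dot\tau_p|\le C\tau_p$. For $t_0$ small, it follows that
\begin{equation}\label{slow}
\tau_p\text{ varies by at most a factor }2\text{ on }[0,t'],\qquad \dot\xi_p\ge\tau_p/2 .
\end{equation}
Finally, $\big|\frac d{dt}|\Gamma|\big|\le C\int_\Gamma\tau\,ds\le C$. So the length bounds in \eqref{boot} are strict when $t_0$ is small.

\subsection{Controlling the outer scales}
Let $\theta_p$ be the determination of the angle which is continuous in time and starts from $\theta_p^0$. Put $E_p=|\theta_p-\vartheta(\xi_p;\theta_p^0)|$. This does not depend on the determination of $\theta^0_p$.

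\begin{lemma}\label{outer}
There is $\Lambda\ge1$ such that, if $t_0$ is small, then for all $p$ and $0<t\le t'$
$$
E_p\le Cte^{\Lambda\xi_p},\qquad \Big|S_p-\frac{\sigma(\xi_p)}t\Big|\le C(1+\xi_p)e^{\Lambda\xi_p}.
$$
\end{lemma}

\begin{proof}
Let $G_p=E_pe^{-\Lambda\xi_p}$ and $h(t)=\max_pG_p$. We assume $\Lambda t_0\le1/2$. The constants in this proof do not depend on $\Lambda$. For $\pm s>0$ write $e(s)=\exp\big(i\theta_\pm(t\log(1/|s|))\big)$.

Let $w$ be the point with coordinate $s$, where $|s|\ge r_o$. It is outside the core, and $|s|\le r_w\le2|s|$. By \eqref{slow}, at all earlier times its value of $r$ was at most $r_w^{1/2}$. If $r_w$ is small, the particle has therefore stayed on the same side of $o$. Then (I2) shows that $\theta_w^0$ is within $Cr_w^{\gamma/2}$ of $\pm\beta_0/2$, modulo $2\pi$. If $r_w$ is not small, this is trivial. Using \eqref{vartheta} and $e^{\xi_w}=r_w^{-t}$, we obtain
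$$
|T(s)-e(s)|\le h|s|^{-\Lambda t}+Ct+C|s|^{\gamma/4}\qquad\text{for }|s|\ge r_o .
$$
For $|s|<r_o$ we use the bound $2$. We average between $0$ and $s$, noting that $|e(s')-e(s)|\le t\log(s/s')$ for $s'$ in this range. This gives
$$
|\langle T\rangle_s-e(s)|\le2h|s|^{-\Lambda t}+Ct+C|s|^{\gamma/4}+2r_o/|s| .
$$
Furthermore,
$$
\Big|\frac{T(s)}{\overline{\langle T\rangle_s}}-e(s)^2\Big|\le K\big(|T(s)-e(s)|+|\langle T\rangle_s-e(s)|\big),
$$
and by \eqref{sys},
$$
\frac1{4\pi}\int_{|s|>2r_p}e(s)^2\,\frac{ds}s=\frac{\sigma(\xi_p)}t+O(1).
$$
Inserting these bounds in \eqref{Sd}, we find
\begin{equation}\label{Serr}
\Big|S_p-\frac{\sigma(\xi_p)}t\Big|\le C_1\big(1+\xi_p+h\tau_pe^{\Lambda\xi_p}\big).
\end{equation}

Since $\dot\xi_p=\tau_p+O(\xi_p)$, we have
$$
\frac d{dt}\vartheta(\xi_p;\theta_p^0)=\im\Big(\frac{\sigma(\xi_p)}te^{-2i\vartheta}\Big)+O(\xi_p).
$$
We subtract this from \eqref{Teq} and use $|\sigma(\xi_p)|/t\le\tau_p/2\pi$, \eqref{Serr} and \eqref{slow}. The result is
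$$
\dot G_p\le\tau_p\Big[\Big(\frac1\pi-\frac\Lambda2\Big)G_p+C_1h\Big]+C .
$$
Choose $\Lambda=4C_1+1$. The bracket is negative whenever $G_p>h/2$. As $h(0)=0$, Lemma \ref{mp} gives $h\le Ct$. Both claims follow, the second from \eqref{Serr}.
\end{proof}

In particular,
\begin{equation}\label{Souter}
|S_p|\le\frac{\tau_p}{2\pi}+C\qquad\text{if }\xi_p\le\xi_1 .
\end{equation}

\subsection{Controlling the inner scales}
Lemma \ref{outer} is of no use when $\xi_p$ is large. In that region we use the integrability of $m$.

\begin{lemma}\label{inner}
If $t_0$ is small and $\xi_p\ge\xi_1-1$, then $|tS_p-\sigma_\infty|\le3\eta$, and $|\theta_p-\theta_\infty|\le3\eta$ modulo $2\pi$.
\end{lemma}

\begin{proof}
Choose $\xi_0>\xi_1$ so that $C\int_{\xi_0}^\infty m\le\eta/2$, where $C$ is the first constant in \eqref{Sb}. For $t_0$ small, Lemma \ref{outer} and \eqref{xi1} give $|tS_p-\sigma_\infty|\le2\eta$ when $\xi_1-1\le\xi_p\le\xi_0$. If $\xi_p>\xi_0$, then by continuity along $\Gamma$ there is a point $q$ with $\xi_q=\xi_0$. By \eqref{Sb},
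$$
t|S_p-S_q|\le Ct\,m(\xi_p)+C\int_{\xi_0}^\infty m\le\eta
$$
for $t_0$ small. This proves the first bound.

The function $\xi_p(t)$ increases from $0$. Let $t_1$ be the time at which it equals $\xi_1-1\ge1$. By \eqref{slow}, $r_p(0)\le e^{-1/(2t_0)}$. So, by (I2), we can choose $\theta_p^0$ within $Ce^{-\gamma/(2t_0)}$ of the interval with endpoints $\pm\beta_0/2$. Solutions $\vartheta$ which start in this interval stay between $\theta_-$ and $\theta_+$. Hence \eqref{vartheta}, \eqref{xi1} and Lemma \ref{outer} give $|\theta_p(t_1)-\theta_\infty|\le2\eta$, if $t_0$ is small.

For $t\ge t_1$, the first bound and \eqref{Teq} show that $\psi=\theta_p-\theta_\infty$ satisfies
$$
|t\dot\psi+a_\infty\sin2\psi|\le3\eta .
$$
Since $a_\infty\sin6\eta>3\eta$, the function $\psi$ cannot leave $[-3\eta,3\eta]$.
\end{proof}

By the choice of $\eta$, any points $w,w'$ with $\xi_w,\xi_{w'}\ge\xi_1-1$ satisfy
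\begin{equation}\label{aligned}
|tS_w\bar T_w\bar T_{w'}-a_\infty|\le\delta,\qquad |t\lambda_w-a_\infty|\le\delta,\qquad |tS_w\bar T_we^{-i\theta_\infty}-a_\infty|\le\delta .
\end{equation}
From now on we also require $t_0\log(1+R)\le1$.

\subsection{Evolution of $N$}
Let $G=|T_p-T_q|/W_{pq}$ and consider a pair with $G>N/2$. By \eqref{far}, $x_{pq}<R$. By \eqref{Sa}, $|S_p-S_q|\le C|T_p-T_q|$. Write $\tau=\log(1/r_{pq})$ and $\xi=t\tau$. Lemma \ref{pair} gives, for almost every time,
\begin{equation}\label{Geq}
\frac{\dot G}G\le-\re(S_p\bar T_p\bar T_q)-\frac{\lambda_p+\lambda_q}2-\gamma\,\frac{\dot x_{pq}}{x_{pq}}-\frac{m'(\xi)}{m(\xi)}\,\dot\xi+C .
\end{equation}

\emph{Case $\xi<\xi_1$.} By \eqref{Souter}, both $|S_p|$ and $|S_q|$ are at most $\tau/2\pi+C$. By \eqref{rates}, $|\dot x_{pq}/x_{pq}|\le\tau/\pi+C$. Here $m'/m=1$ and $\dot\xi\ge\tau-C$. Therefore
$$
\frac{\dot G}G\le\Big(\frac2\pi-1\Big)\tau+C\le C .
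$$

\emph{Case $\xi>\xi_1$.} The logarithmic derivatives of $d(p,q)$ and $r_{pq}$ are means of $\lambda$ over points with $r_w\le(1+R)r_{pq}$. These points, together with $p$ and $q$, have $\xi_w\ge\xi_1-1$. So \eqref{aligned} applies, and $|\dot x_{pq}/x_{pq}|\le2\delta/t$. Moreover,
$$
-\frac{m'(\xi)}{m(\xi)}\,\dot\xi=\nu\Big(\frac1t+\frac{\dot\tau}\tau\Big)\le\frac\nu t+C .
$$
Then \eqref{Geq} and the choice of $\delta$ yield
$$
\frac{\dot G}G\le\frac{-2a_\infty+4\delta+\nu}t+C\le C .
$$

For a given pair, $\xi=\xi_1$ at one time at most. Thus $\dot G\le CA$ for almost every time at which $G>N/2$. By Lemma \ref{mp} and (I1), $N(t)\le A_0+CAt$. This is less than $A$ when $t_0$ is small.

\subsection{Control of $\|F\|_{L^\infty}$}\label{arcchord}
Fix a pair $p\ne q$, and now let $\tau=\min(\tau_p,\tau_q)$ and $\xi=t\tau$.

Suppose $\xi\ge\xi_1$ at time $t$. The shorter arc lies in $\{r_w\le3\max(r_p,r_q)\}$, so $\xi_w\ge\xi_1-1$ on it. By Lemma \ref{inner}, $F(p,q)\le1/\cos3\eta\le2$.

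Otherwise $\xi<\xi_1$ on all of $[0,t]$. Then \eqref{rates}, \eqref{Souter} and \eqref{slow} give
$$
\frac d{dt}\log F(p,q)\le\frac\tau\pi+C\le\dot\xi+C ,
$$
so that $F(p,q)\le K_0e^{\xi_1+Ct_0}$.

In both cases $F(p,q)\le K/2$ for $t_0$ small. This completes the proof of Proposition \ref{apriori}. In particular, all the estimates above hold on $[0,t_0]$. \qed

\subsection{Passage to the limit}
Fix $0<t\le t_0$. We first check the bounds of Theorem \ref{flat} for $\Gamma^\eps(t)$.

Let $r_p\le r_q$ and $\ell=d(p,q)$. We may assume $\ell\le1/16$. If $r_p\ge\sqrt\ell$, then $|T_p-T_q|\le AW_{pq}\le C\ell^{\gamma/2}$. Otherwise $r_q\le2\sqrt\ell$, so $\tau_q\ge\frac14\log(1/\ell)$. Since $m(\xi)\le C\xi^{-\nu}$, \eqref{chain} gives
$$
|T_p-T_q|\le Ct^{-\nu}\tau_q^{1-\nu}\le Ct^{-\mu-1}\varphi_\mu(\ell).
$$
Together with \eqref{boot}, this is \eqref{main1}.

By \eqref{boot} and \eqref{chain} we also have $|T_p-T_q|\le Cm(\xi_p)\min(x_{pq}^\gamma,x_{pq}^{1/4})$ for $r_p\le r_q$. If $\gamma>1/2$, integrating first in $q$ bounds the left side of \eqref{main3} by
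$$
C\int_\Gamma m(\xi_p)^2\,\frac{ds(p)}{r_p}\le C\int_0^\infty m(t\tau)^2\,d\tau\le\frac Ct .
$$

The upper bound in \eqref{main2} follows from \eqref{us} and \eqref{Sc}. For the lower bound, note that $r_o(t)\le r_o(0)^{1/2}\le C\sqrt\eps$. So, for small $\eps$, there is a point $p$ with $\xi_p=\xi_1$ and $d(p,o)\ge\frac12e^{-\xi_1/t}$. Integrating \eqref{us} from $o$ to $p$ and using \eqref{aligned}, we get
\begin{equation}\label{lower}
|u^\eps(p,t)-u^\eps(o,t)|\ge\frac{a_\infty-\delta}t\,d(p,o)\ge\frac{|p-o|}{2t},\qquad |p-o|\ge\frac{e^{-\xi_1/t}}{2K}.
\end{equation}

Now let $\eps\to0$. The initial vorticities converge in $L^1$, so the velocities and the flows converge locally uniformly. Hence $\Gamma^\eps(t)\to\partial D(t)$ in the Hausdorff distance. By \eqref{main1} and the length bounds, a subsequence of the constant speed parametrizations converges in $C^1$. The limit satisfies \eqref{main1}, so it is a $C^1$ Jordan curve, and its image is $\partial D(t)$. Fatou's lemma gives \eqref{main3}. The Lipschitz bound passes to the limit, and so does \eqref{lower} along a further subsequence. This proves \eqref{main2} and Theorem \ref{flat}. \qed

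\section{Proof of Theorem \ref{blow}}\label{proof2}

Given $\mu>1$, choose $\Theta\in(\pi/2,\pi)$ so close to $\pi/2$ that $2a_\infty(\Theta)-1>\mu$. Take any domain whose boundary is smooth up to a single corner of angle $\Theta$. Theorem \ref{flat} applies to it with $\gamma=3/4$. Let $(\tilde\omega,\tilde u)$ be the corresponding solution, let $t_*=t_0$, and define for $0\le t\le t_*$
$$
\omega(z,t)=\tilde\omega(\bar z,t_*-t),\qquad u(z,t)=-\overline{\tilde u(\bar z,t_*-t)} .
$$
This pair solves \eqref{euler}. It has the form \eqref{patch}, with $D(t)$ the mirror image of the patch of $\tilde\omega$ at time $t_*-t$. By the uniqueness theorem of \cite{Y}, it is the solution with initial patch $D(0)$.

Properties (1) and (2) follow from \eqref{main1}--\eqref{main3} at time $t_*-t$. The domain $D(t_*)$ is the mirror image of the one we chose. It satisfies the arc-chord condition and has property (3). \qed

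\end{document}
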